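\documentclass[a4paper,english]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=3.2cm,right=3.2cm,top=3cm,bottom=3cm]{geometry}
\usepackage{hyperref}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\PrePer}{PrePer}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\nsum}{\sideset{}{^*}\sum}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\title[Uniform boundedness over infinite extensions]{Uniform Boundedness of Preperiodic Points over Infinite Extensions of Function Fields}
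\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\phi(z)$ be a non-isotrivial rational function of degree $d\geq2$ over the function field $K$ of a complex curve. We prove that the number of preperiodic points of $\phi$ in the maximal abelian extension of $K$ is bounded in terms of $d$ and the gonality of $K$ alone. A similar bound holds over every Galois extension of $K$ whose group satisfies a given law. The proof shows that long finite orbits force ramification, by means of an inequality for cross-ratios that comes from the braid group. Along the way we obtain an Abel--Ruffini theorem for periodic points: unless $\phi$ is a Latt\`es map, the Galois group of every point of large period $n$ involves an alternating group of degree exponential in $n$.
\end{abstract}
\maketitle

\section{Introduction}
The torsion of an elliptic curve over $\mathbb{Q}$ stays uniformly bounded even over some very large fields. For example, Chou \cite{Chou} deduced from the classification of rational isogenies that the torsion subgroup over $\mathbb{Q}^{\mathrm{ab}}$ has order bounded independently of the curve. In dynamics, the role of torsion is played by the set $\PrePer(\phi,L)$ of points of $\PP^1(L)$ with finite forward orbit under a rational map $\phi$. Morton and Silverman \cite{MS} conjectured that its size is bounded in terms of $\deg\phi$ and $[L:\mathbb{Q}]$ when $L$ is a number field. For infinite extensions, finiteness is already difficult. It was proved for non-special polynomials over cyclotomic closures by Dvornicich and Zannier \cite{DZ}, and very recently for non-special rational maps over maximal abelian extensions by Ferraguti and Pagano \cite{FP}. Neither result is uniform in the map.

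More is known about uniformity when the ground field is a \emph{complex function field}, that is, a finite extension $K$ of $\C(t)$. The degree of a number field is then replaced by the \emph{gonality}, the least possible value of $[K:\C(t)]$ as $t$ varies. One must also exclude \emph{isotrivial} maps, those conjugate over $\overline{K}$ to a map with constant coefficients. Doyle and Poonen \cite{DP} proved uniform boundedness for the maps $z^d+c$, Looper \cite{Looper} deduced it for polynomials from the $abcd$ conjecture, and Looper and Yap \cite{LY} proved the analogue for abelian varieties. For general rational maps there is the following result \cite{JX}.

\begin{theorem}[Ji--Xie]\label{thm:JX}
Let $S$ be a complex algebraic curve in the moduli space of rational maps of degree $d\geq2$, and let $\gamma\geq1$. There is a constant $C(S,\gamma)$ such that
\[\#\PrePer(\phi,K)\leq C(S,\gamma)\]
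for every complex function field $K$ of gonality at most $\gamma$ and every non-isotrivial $\phi\in K(z)$ whose conjugacy class lies on $S$.
\end{theorem}

In view of Chou's theorem, it is natural to ask for a bound that holds for all non-isotrivial maps of degree $d$ and over all of $K^{\mathrm{ab}}$. Bounds in terms of gonality do not reach this far, because the finite subextensions of $K^{\mathrm{ab}}/K$ have unbounded gonality. We prove that such a bound exists, and that commutativity can be replaced by any identity. A \emph{law of length $\ell\geq1$} is a reduced word $w$ of length $\ell$ in a free group, and a group \emph{satisfies} $w$ if every substitution of its elements into $w$ gives $1$.

\begin{theorem}\label{thm:law}
Let $K$ be a complex function field of gonality at most $\gamma$, and let $\phi\in K(z)$ be non-isotrivial of degree $d\geq2$. Let $L/K$ be a Galois extension, possibly infinite, whose group satisfies a law of length $\ell$. Then
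\[\#\PrePer(\phi,L)\leq C(d,\gamma,\ell).\]
\end{theorem}

The case $L=K$ is the geometric uniform boundedness conjecture for $\PP^1$ as formulated in \cite{JX}. Our interest is in infinite extensions. The laws $xyx^{-1}y^{-1}$ and $x^{D!}$ give the first two statements below. The third is a dynamical counterpart of the uniform boundedness of cyclic isogenies. It follows from the first, since the points of a Galois-stable cycle generate a cyclic extension.

\begin{corollary}\label{cor:main}
Let $K$ and $\phi$ be as in Theorem \ref{thm:law}.
\begin{enumerate}
\item[\textup{(1)}] We have $\#\PrePer(\phi,K^{\mathrm{ab}})\leq C(d,\gamma)$.
\item[\textup{(2)}] If $K^{(D)}$ is the compositum of all extensions of $K$ of degree at most $D$, then $\#\PrePer(\phi,K^{(D)})\leq C(d,\gamma,D)$.
\item[\textup{(3)}] Every $\Gal(\overline{K}/K)$-stable cycle of $\phi$ has length at most $C(d,\gamma)$.
\end{enumerate}
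\end{corollary}

For periodic points we can say much more. Write $G(\alpha/K)$ for the group of the Galois closure of $K(\alpha)/K$, and say that a group \emph{involves} $H$ if $H$ is a quotient of one of its subgroups. For $z^d+t$, the Galois groups of periodic points are wreath products of cyclic groups with large symmetric groups; see Bousch \cite{Bousch} and Morton \cite{Morton}. Part of this structure is present for every non-isotrivial map other than the \emph{Latt\`es maps}, which are the finite quotients of affine self-maps of elliptic curves.

\begin{theorem}\label{thm:alt}
There are constants $\delta=\delta(d)>0$ and $n_0=n_0(d,\gamma)$ with the following property. Let $K$ and $\phi$ be as in Theorem \ref{thm:law}, and assume that $\phi$ is not a Latt\`es map. If $\alpha\in\PP^1(\overline{K})$ has exact period $n\geq n_0$, then $G(\alpha/K)$ involves an alternating group $A_m$ with
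\[m\geq e^{\delta n}.\]
In particular, at most $C(d,\gamma)$ periodic points of $\phi$ are solvable by radicals over $K$.
\end{theorem}

\begin{remark}
Theorem \ref{thm:law} fails for the full solvable closure of $K$, which contains all iterated preimages of the fixed points of any quadratic map. Theorem \ref{thm:alt} fails for the Latt\`es map induced by multiplication by $3$, since the points of $2$-power order give solvable periodic points. We make no claim over number fields or in positive characteristic, as the proofs use the topology of complex curves.
\end{remark}

\begin{remark}\label{rem:sketch}
Both theorems come from playing two facts against each other. The first is that a field containing a finite orbit $x_0,\dots,x_{n-1}$ of a non-isotrivial, non-Latt\`es map is highly ramified. Think of the $x_j$ as sections of a ruled surface. They must often cross a wandering critical section $c$, and at each crossing $x_{j+1}$ is tangent to $\phi(c)$. But the number of tangencies between one section and a family of nearly disjoint sections is essentially bounded by twice the genus of the base. So the genus, divided by the degree of the field, grows at least linearly in $n$. For a fixed map, Ji and Xie \cite{JX} proved by different methods that this ratio tends to infinity.

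The second fact is that inertia groups at places of good reduction have small support, because a complex rational map has only $2d-2$ critical points. Thus the Galois group contains many non-trivial elements of small support, and the rest is group theory.
\end{remark}

The paper is organized as follows. Section \ref{sec:braids} contains the bound on tangencies; see Theorem \ref{thm:tangency}. In Section \ref{sec:ram} we combine it with an equidistribution estimate to bound the ramification of preperiodic points from above and below. We prove Theorem \ref{thm:alt} in Section \ref{sec:periodic} and Theorem \ref{thm:law} in Section \ref{sec:laws}.

\section{Braids and Cross-Ratios}\label{sec:braids}
Let $X$ be a compact Riemann surface of genus $g$. We identify $\PP^1(\C(X))$ with the set of holomorphic maps $X\to\PP^1$. For two such maps $x=[x_0:x_1]$ and $y=[y_0:y_1]$ and a point $v\in X$, put $x\wedge y=x_0y_1-x_1y_0$ and
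\[\lambda_v(x,y)=\ord_v(x\wedge y)-\min_i\ord_v(x_i)-\min_i\ord_v(y_i).\]
This is the order of contact of $x$ and $y$ at $v$, with $\lambda_v(x,x)=\infty$. It is non-negative and satisfies $\lambda_v(x,z)\geq\min\{\lambda_v(x,y),\lambda_v(y,z)\}$. By the product formula,
\begin{equation}\label{eq:product}
\sum_{v\in X}\lambda_v(x,y)=\deg x+\deg y\qquad\text{for }x\neq y.
\end{equation}
We write $s^+=\max\{s,0\}$. The goal of this section is the following bound on tangencies, in which no coefficient depends on the number $M$ of targets.

\begin{theorem}\label{thm:tangency}
Let $u,a_1,\dots,a_M\in\PP^1(\C(X))$ be distinct, where $M\geq2$, and put $\mu_v=\max_{i\neq j}\lambda_v(a_i,a_j)$. Then
\[\sum_{v\in X}\Big(\max_j\lambda_v(u,a_j)-1\Big)^+\leq 2g+2\sum_{v\in X}\mu_v+2\deg u+\deg a_1+\deg a_2.\]
\end{theorem}

This is a truncated second main theorem with moving targets, in the spirit of Yamanoi \cite{Yamanoi}. We derive it from a standard invariant of braids, the \emph{fractional Dehn twist coefficient}. Let $B_M$ be the braid group on $M$ strands, and let $\Delta^2\in B_M$ be the central braid obtained by rotating the plane through one full turn.

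\begin{theorem}[Malyutin]\label{thm:FDTC}
There is a conjugation-invariant function $\omega:B_M\to\mathbb{R}$ such that, for all $\sigma,\tau\in B_M$ and $k\in\Z$:
\begin{enumerate}
\item[\textup{(a)}] $|\omega(\sigma\tau)-\omega(\sigma)-\omega(\tau)|\leq1$ and $\omega(\sigma^k)=k\,\omega(\sigma)$;
\item[\textup{(b)}] $\omega(\Delta^2\sigma)=\omega(\sigma)+1$;
\item[\textup{(c)}] $\omega$ vanishes on the standard subgroup $B_a\times B_{M-a}$ whenever $0<a<M$.
\end{enumerate}
\end{theorem}

See \cite{Malyutin}, or the summary in \cite{FH}. One may define $\omega$ as the translation number of the Nielsen--Thurston action of $B_M$ on the line \cite[Theorem 4.16]{IK}. The braids in (c) fix an essential arc issuing from the boundary of the disk, and so have a fixed point in this action.

For $M=3$, the next statement is the Mason--Stothers inequality up to an additive constant. Its proof follows that of the Milnor--Wood inequality \cite{Wood}.

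\begin{proposition}\label{prop:units}
Let $S\subset X$ be finite. Let $b_1=0$, $b_2=1$, $b_3,\dots,b_M$ be meromorphic functions on $X$ whose values are finite and pairwise distinct at every point outside $S$. Put $m_v=\max_{j\geq2}(-\ord_v b_j)\geq0$. Then
\[\sum_{v\in X}m_v\leq 2g+\#S.\]
\end{proposition}
\begin{proof}
We have $m_v=0$ outside $S$, so we may assume that $S\neq\varnothing$. The functions $b_j$ map $X\setminus S$ to the configuration space of $M$ points in $\C$, and this gives a homomorphism $\pi_1(X\setminus S)\to B_M$. The standard presentation of $\pi_1(X\setminus S)$ yields a relation
\begin{equation}\label{eq:relation}
\prod_{i=1}^g[\sigma_i,\tau_i]\cdot\prod_{v\in S}\beta_v=1,
\end{equation}
where $\beta_v$ is conjugate to the braid traced by the $b_j$ along a small positive circle around $v$.

Let $s$ be a local coordinate at $v\in S$. The functions $s^{m_v}b_j$ are holomorphic at $v$. The first of them is zero, and at least one does not vanish at $v$. Hence some real line in $\C$ misses their values at $v$ and separates these values into two non-empty sets. Along a small circle around $v$ the functions $s^{m_v}b_j$ never meet this line, so they trace a braid conjugate into some $B_a\times B_{M-a}$. Since $s^{m_v}$ winds $m_v$ times around $0$, this braid is also conjugate to $\Delta^{2m_v}\beta_v$. Theorem \ref{thm:FDTC} therefore gives $\omega(\beta_v)=-m_v$.

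Next, $\omega(\sigma)+\omega(\tau\sigma^{-1}\tau^{-1})=0$, so $|\omega([\sigma,\tau])|\leq1$ for all $\sigma,\tau$. Applying (a) to the $g+\#S$ factors in \eqref{eq:relation}, we find that $\sum_v m_v\leq g+(g+\#S-1)$.
\end{proof}

\begin{proof}[(Proof of Theorem \ref{thm:tangency})]
Put $\nu_v=\max_j\lambda_v(u,a_j)$, and let $S$ be the set of $v$ with $\mu_v>0$ or $\nu_v>0$. The cross-ratios
\[b_j=\frac{(a_j\wedge a_1)(a_2\wedge u)}{(a_j\wedge u)(a_2\wedge a_1)}\]
satisfy the hypotheses of Proposition \ref{prop:units}. For $j\geq2$ we have
\[-\ord_v b_j=\lambda_v(a_j,u)+\lambda_v(a_2,a_1)-\lambda_v(a_j,a_1)-\lambda_v(a_2,u).\]
Together with $m_v\geq0$, this shows that $m_v\geq\nu_v-\mu_v-\lambda_v(a_1,u)-\lambda_v(a_2,u)$. Summing over $v$ and using \eqref{eq:product}, we obtain
\[\sum_v\nu_v\leq 2g+\#S+\sum_v\mu_v+2\deg u+\deg a_1+\deg a_2.\]
The theorem follows, because $\#S\leq\sum_v\mu_v+\#\{v:\nu_v>0\}$.
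\end{proof}

\section{Ramification Estimates for Finite Orbits}\label{sec:ram}
We begin with some notation. Let $F=\C(t)$. A finite extension $L/F$ is the function field of a compact Riemann surface $X_L$ of genus $g_L$, and we abbreviate
\[\nsum_v=\frac{1}{[L:F]}\sum_{v\in X_L}.\]
The \emph{height} of $x\in\PP^N(L)$ is $h(x)=\deg(x)/[L:F]$. We measure the ramification of $L$ by
\[\rho(L)=\frac{2g_L-2}{[L:F]}+2\;\geq\;\frac{2g_L}{[L:F]}.\]
If $L'/L$ is finite with ramification indices $e(v'/L)$, then the Riemann--Hurwitz formula reads
\begin{equation}\label{eq:RH}
\rho(L')-\rho(L)=\frac{1}{[L':F]}\sum_{v'\in X_{L'}}\big(e(v'/L)-1\big).
\end{equation}
The points above a finite set $S\subset X_L$ contribute at most $\#S/[L:F]$ to the right side.

Now let $\phi=[\Phi_0:\Phi_1]\in L(z)$ be non-isotrivial of degree $d\geq2$, and let $h(\phi)$ be the height of its coefficient vector in $\PP^{2d+1}$. Given $v\in X_L$, scale the coefficients so that their least order at $v$ is zero, and let $r_v$ be the order of the resultant of $\Phi_0$ and $\Phi_1$. We call $v$ \emph{good} if $r_v=0$ and \emph{bad} otherwise. All error terms will be measured by
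\[R=R(\phi)=\nsum_v r_v=2d\,h(\phi)>0.\]
Note that there are at most $[L:F]R$ bad points. Both $\lambda_v$ and $r_v$ are multiplied by the ramification index when $L$ is enlarged, so $h$ and $R$ do not depend on $L$. Finally, let $\hat h(x)=\lim d^{-n}h(\phi^n(x))$ be the canonical height. The main result of this section is the following pair of bounds.

\begin{theorem}\label{thm:ram}
Let $\phi\in L(z)$ be non-isotrivial of degree $d\geq2$, and let $\alpha\in\PP^1(\overline{F})$ be preperiodic.
\begin{enumerate}
\item[\textup{(1)}] If $m=[L(\alpha):L]$, then $\rho(L(\alpha))\leq\rho(L)+10R\log_2(2m)$.
\item[\textup{(2)}] Suppose that $\alpha\in\PP^1(L)$, that its forward orbit has $n$ points, and that $c\in\PP^1(L)$ is a critical point of $\phi$. Then
\[\rho(L)\geq n\,\hat h(c)-C(d)\,R\,n^{3/4}\log(2n).\]
\end{enumerate}
\end{theorem}

We first record some standard estimates, keeping track of their dependence on $\phi$.

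\begin{lemma}\label{lem:local}
Let $x,y\in\PP^1(L)$, and let $c\in\PP^1(L)$ be a critical point of $\phi$. Then:
\begin{enumerate}
\item[\textup{(a)}] $\lambda_v(\phi(x),\phi(y))\geq\lambda_v(x,y)-2r_v$;
\item[\textup{(b)}] $\lambda_v(\phi(x),\phi(c))\geq2\lambda_v(x,c)-2r_v$;
\item[\textup{(c)}] $|h(\phi(x))-d\,h(x)|\leq R$, \ $|\hat h(x)-h(x)|\leq R$, and $h(c)\leq R$.
\end{enumerate}
\end{lemma}
\begin{proof}
Scale all coordinates and coefficients to have least order zero at $v$. The resultant identities give $0\leq\min_i\ord_v\Phi_i(x)\leq r_v$. We can write
\[\Phi_0(x)\Phi_1(y)-\Phi_1(x)\Phi_0(y)=(x\wedge y)\,Q(x,y),\]
where $Q$ has $v$-integral coefficients, and (a) follows. The critical points are the roots of the form $Q(z,z)$. If $\lambda_v(x,c)>0$, we may choose coordinates of $x$ and $c$ that agree to order $\lambda_v(x,c)$. Hence $\ord_vQ(x,c)\geq\lambda_v(x,c)$, which gives (b).

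Summing the bounds on $\min_i\ord_v\Phi_i(x)$ gives $0\leq d\,h(x)+h(\phi)-h(\phi(x))\leq R$. This proves the first inequality in (c), and the second follows by telescoping. The coefficients of $Q(z,z)$ are quadratic forms in those of $\phi$, so $h(c)\leq2h(\phi)\leq R$ by Gauss's lemma.
\end{proof}

Next we need to know that preperiodic points rarely meet each other, but often meet a wandering point. Fix an integer $N\geq2$, and put
\[k=\lceil\log_2N\rceil,\qquad T_v=3k\,r_v,\qquad T=3kR.\]
For $x\neq y$, we measure the contact beyond the threshold $T_v$ by
\[I_v(x,y)=\big(\lambda_v(x,y)-T_v\big)^+\qquad\text{and}\qquad I(x,y)=\nsum_vI_v(x,y).\]
Again, $I(x,y)$ does not depend on the field used to compute it. The following lemma is a discrete form of the energy estimates of Baker \cite{Baker} and of Favre and Rivera-Letelier \cite{FRL}. We include a proof because we need constants that are linear in $R$.

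\begin{lemma}\label{lem:energy}
Let $Z\subset\PP^1(\overline{F})$ be a set of $M$ preperiodic points, where $1\leq M\leq N$, and let $c\in\PP^1(\overline{F})\setminus Z$. Then
\[\sum_{\substack{x,x'\in Z\\ x\neq x'}}I(x,x')\leq3MT\qquad\text{and}\qquad\sum_{x\in Z}I(x,c)\geq M\,\hat h(c)-3\sqrt{M}\,T.\]
\end{lemma}
\begin{proof}
We enlarge $L$ so that it contains all the points that appear. Define
\[\langle x,y\rangle=\nsum_v\min\{\lambda_v(x,y),T_v\}\in[0,T],\]
and extend this pairing bilinearly to divisors with real coefficients. For each $v$ and $s$, the condition $\lambda_v(x,y)\geq s$ is an equivalence relation, so its indicator function is a positive semidefinite kernel. Summing over $1\leq s\leq T_v$ and over $v$ shows that $\langle\cdot,\cdot\rangle$ is positive semidefinite. We have $\langle x,x\rangle=T$, and \eqref{eq:product} gives $\langle x,y\rangle=h(x)+h(y)-I(x,y)$ for $x\neq y$. Hence, if $D=\sum a_x[x]$ and $D'=\sum b_x[x]$ have degree zero, then
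\begin{equation}\label{eq:pairing}
\langle D,D'\rangle=\sum_xa_xb_x\big(T-2h(x)\big)-\sum_{x\neq y}a_xb_y\,I(x,y).
\end{equation}

Choose a constant $a\in\C$ that is not a critical value of $\phi^k$ and that satisfies $\lambda_v(\phi^k(x),a)=0$ for all bad $v$ and all $x\in Z\cup\{c\}$. Only finitely many constants are excluded. The set $Y=\phi^{-k}(a)$ has $d^k\geq N$ elements, and it is disjoint from $Z\cup\{c\}$ because bad points exist. Let $x\in Z\cup\{c\}$. If $v$ is bad, then $I_v(x,y)=0$ for all $y\in Y$ by Lemma \ref{lem:local}(a). If $v$ is good, then $\sum_{y\in Y}\lambda_v(x,y)=\lambda_v(\phi^k(x),a)$ by Gauss's lemma. Therefore $\sum_{y\in Y}I(x,y)=h(\phi^k(x))$, and
\begin{equation}\label{eq:reference}
\Big|\,d^{-k}\sum_{y\in Y}I(x,y)-\hat h(x)\Big|\leq\frac{R}{N}.
\end{equation}
Define $Y'$ in the same way from a second constant $a'\neq a$. Lemma \ref{lem:local}(a) shows that $I(y,y')=0$ for all $y\in Y$ and $y'\in Y'$. Now set
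\[D=\frac1M\sum_{x\in Z}[x]-\frac{1}{d^k}\sum_{y\in Y}[y]\qquad\text{and}\qquad D'=[c]-\frac1{d^k}\sum_{y'\in Y'}[y'].\]
Since $\hat h$ vanishes on $Z$, \eqref{eq:pairing} and \eqref{eq:reference} give
\[\langle D,D\rangle+\frac1{M^2}\sum_{x\neq x'\in Z}I(x,x')\leq\frac TM+\frac TN+\frac{2R}{N}\leq\frac{3T}{M}.\]
Both terms on the left are non-negative. This proves the first claim, and also shows that $\langle D,D\rangle\leq3T/M$. Moreover $\langle D',D'\rangle\leq2T$, and $D$ and $D'$ have disjoint supports. By the Cauchy--Schwarz inequality, \eqref{eq:pairing} and \eqref{eq:reference},
\[T\sqrt{6/M}\;\geq\;\langle D,D'\rangle\;\geq\;\hat h(c)-\frac RN-\frac1M\sum_{x\in Z}I(x,c).\]
The second claim follows, since $R\leq T/3$ and $\sqrt6+1/3<3$.
\end{proof}

The upper bound in Theorem \ref{thm:ram} also uses the fact that ramification makes conjugates collide.

\begin{lemma}\label{lem:disc}
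Let $x=x_1,\dots,x_m$ be the conjugates over $L$ of a point $x\in\PP^1(\overline{F})$, and let $S\subset X_L$ be finite. Then
\[\rho(L(x))-\rho(L)\leq\frac{\#S}{[L:F]}+\sum_{i=2}^m\;\nsum_{v\nmid S}\lambda_v(x,x_i),\]
where $v$ runs over the points of the Galois closure $\widetilde L$ of $L(x)/L$ that do not lie above $S$. In particular, $\rho(L(x))\leq\rho(L)+2m\,h(x)$.
\end{lemma}
\begin{proof}
Let $v\in X_{\widetilde L}$ lie above $v'\in X_{L(x)}$, with ramification index $e(v/v')$. Since $x$ is a function on $X_{L(x)}$, it has contact of order at least $e(v/v')$ at $v$ with the constant $x(v)$. The same is then true of each of its $e(v'/L)$ images under the inertia group of $v$ in $\Gal(\widetilde L/L)$. Hence
\[\sum_{i\geq2}\lambda_v(x,x_i)\geq\big(e(v'/L)-1\big)\,e(v/v').\]
Now sum over $v\nmid S$, using \eqref{eq:RH} and $\sum_{v|v'}e(v/v')=[\widetilde L:L(x)]$. For the last statement, take $S=\varnothing$ and use \eqref{eq:product}.
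\end{proof}

\begin{proof}[(Proof of Theorem \ref{thm:ram})]
For (1) we may assume that $m\geq2$. Apply Lemma \ref{lem:energy} with $N=M=m$ to the set of conjugates of $\alpha$. Since $I$ is Galois invariant, we get $\sum_{\alpha'\neq\alpha}I(\alpha,\alpha')\leq3T$. At good points $I_v=\lambda_v$, so Lemma \ref{lem:disc}, with $S$ the set of bad points, gives
\[\rho(L(\alpha))-\rho(L)\leq R+9R\lceil\log_2m\rceil\leq10R\log_2(2m).\]

For (2), note that $\hat h(c)\leq2R$ and $\rho(L)\geq0$. So we may assume that $n\geq9$ and $\hat h(c)>0$. In particular, $c$ is not preperiodic. Take $N=n$, and put
\[x_j=\phi^j(\alpha),\qquad A=\lceil\sqrt n\,\rceil,\qquad M=n-A,\qquad Z=\{x_0,\dots,x_{M-1}\}.\]
Let $E_v$ be the sum of $I_v(x_i,x_j)$ over all ordered pairs of distinct indices $i,j<n$. Lemma \ref{lem:energy} gives $\sum^*_vE_v\leq3nT$. We proceed in three steps, with implied constants depending only on $d$.

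\medskip\noindent\textbf{Step (1):} \emph{The points $x_0,\dots,x_M$ are nearly disjoint.} Let $\mu_v$ be the maximum of $\lambda_v(x_i,x_j)$ over $0\leq i<j\leq M$, and let $(i,j)$ attain it. By Lemma \ref{lem:local}(a), each of the $A$ pairs $(x_{i+l},x_{j+l})$ with $0\leq l<A$ has contact at least $\mu_v-2Ar_v$. All these indices are less than $n$, so $A(\mu_v-2Ar_v-T_v)\leq E_v$. Therefore
\begin{equation}\label{eq:mu}
\nsum_v\mu_v\leq2AR+T+\frac{3nT}{A}=O(\sqrt n\,T).
\end{equation}

\medskip\noindent\textbf{Step (2):} \emph{They meet $c$ often, and mostly one at a time.} For an integer $s>T_v$, let $q_v(s)$ be the number of $x\in Z$ with $\lambda_v(x,c)\geq s$. Then $\sum_{x\in Z}I_v(x,c)=\sum_{s>T_v}q_v(s)$. Any two points counted by $q_v(s)$ have contact at least $s$ with each other. Hence $q_v(s)\geq2$ forces $s\leq\mu_v$, and
\[\sum_{s>T_v}q_v(s)\big(q_v(s)-1\big)\leq E_v.\]
Every integer $q\geq0$ satisfies $q\leq\mathbf{1}_{q\geq1}+n^{1/4}\,\mathbf{1}_{q\geq2}+n^{-1/4}q(q-1)$. Consequently,
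\[\sum_{x\in Z}I_v(x,c)\leq\max_{x\in Z}I_v(x,c)+n^{1/4}\mu_v+n^{-1/4}E_v.\]
Summing over $v$, and using \eqref{eq:mu}, Lemma \ref{lem:energy} and $A\,\hat h(c)\leq2AR$, we find that
\begin{equation}\label{eq:crossings}
\nsum_v\max_{x\in Z}I_v(x,c)\geq n\,\hat h(c)-O(n^{3/4}T).
\end{equation}

\medskip\noindent\textbf{Step (3):} \emph{Crossings become tangencies.} For every $x\in Z$ and every $v$,
\[I_v(x,c)\leq\big(\lambda_v(\phi(x),\phi(c))-1\big)^+.\]
This follows from Lemma \ref{lem:local}(b) if $v$ is good, and from Lemma \ref{lem:local}(a) and $T_v\geq2r_v+1$ if $v$ is bad. Now apply Theorem \ref{thm:tangency} on $X_L$ to $u=\phi(c)$ and $a_j=x_j$ for $1\leq j\leq M$. These points have height $O(R)$ by Lemma \ref{lem:local}(c). Dividing by $[L:F]$ and using \eqref{eq:mu}, we get
\[\nsum_v\max_{x\in Z}I_v(x,c)\leq\rho(L)+O(\sqrt n\,T).\]
Comparing this with \eqref{eq:crossings} proves (2), since $T=O(R\log n)$.
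\end{proof}

To use Theorem \ref{thm:ram}(2) uniformly, we need coordinates in which $\hat h(c)$ is comparable to $R$. These come from the following theorem, which is \cite[Theorem 1]{Ingram} combined with Silverman's comparison of the moduli height with the least height in a conjugacy class, recalled in \cite[\S2]{Ingram}. Here $\hat h_{\mathrm{crit}}$ denotes the sum of the canonical heights of the $2d-2$ critical points, counted with multiplicity.

\begin{theorem}[Ingram]\label{thm:Ingram}
Every non-Latt\`es $f\in\Qbar(z)$ of degree $d\geq2$ has a conjugate $f_0\in\Qbar(z)$ whose coefficient vector has Weil height $h(f_0)\leq C(d)\big(\hat h_{\mathrm{crit}}(f)+1\big)$.
\end{theorem}

\begin{proposition}\label{prop:model}
There are constants $\epsilon>0$ and $n_1$ depending only on $d$, and $C$ and $\gamma'$ depending only on $d$ and $\gamma$, with the following property. Let $[K:F]\leq\gamma$, and let $\phi\in K(z)$ of degree $d\geq 2$ be neither isotrivial nor Latt\`es. Then there are a finite extension $K_0/F$ and a map $\theta\in\PGL_2(\overline{F})$ such that $\psi=\theta\circ\phi\circ\theta^{-1}$ lies in $K_0(z)$ and, with $R=R(\psi)$:
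\begin{enumerate}
\item[\textup{(a)}] $\rho(K_0)\leq CR$.
\item[\textup{(b)}] If $L/K_0$ is finite and $\PP^1(L)$ contains a finite $\psi$-orbit with $n\geq n_1$ points, then $\rho(L)\geq\epsilon nR$.
\item[\textup{(c)}] For each $\alpha\in\PP^1(\overline{F})$, the group $G(\theta(\alpha)/K_0)$ is a quotient of a finite group $\Gamma$ with a normal subgroup $\Gamma_0$, where $\Gamma_0$ embeds in a power of $G(\alpha/K)$ and $\Gamma/\Gamma_0$ embeds in the symmetric group $S_{\gamma'}$.
\end{enumerate}
\end{proposition}
\begin{proof}
The map $\phi$ has $d+1\geq3$ fixed points counted with multiplicity. At most two are totally ramified, and those are simple. So there is a fixed point with a preimage other than itself, and hence $\phi^3(z)=\phi^2(z)$ has at least three distinct solutions. Let $\theta$ send three of them to $0,1,\infty$. Then $\psi$ lies in the variety $V$ of degree $d$ maps $f$ with $f^3=f^2$ on $\{0,1,\infty\}$. There is an extension $K'/K$, of degree bounded in terms of $d$, over which $\theta$ and the critical points of $\psi$ are defined. Let $\gamma'$ be the resulting bound for $[K':F]$. We claim that
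\begin{equation}\label{eq:crit}
h(\psi)\leq C(d)\,\hat h_{\mathrm{crit}}(\psi).
\end{equation}

First let $f\in V(\Qbar)$ be non-Latt\`es, and let $f_0$ be as in Theorem \ref{thm:Ingram}. A conjugacy from $f$ to $f_0$ sends $0,1,\infty$ to preperiodic points of $f_0$, which have height $O_d(h(f_0)+1)$. This bounds the height of the conjugacy, so $h(f)\leq C(d)(\hat h_{\mathrm{crit}}(f)+1)$.

Next suppose that $X=X_{K'}$, the map $\psi$ and its critical points are all defined over $\Qbar$. The Latt\`es maps of degree $d$ form a Zariski closed set, so the last inequality holds for the specializations $\psi_s$ at all but finitely many $s\in X(\Qbar)$. Divide it by a degree one height of $s$, and let this height tend to infinity. By the specialization theorem of Call and Silverman \cite[Theorem 4.1]{CS}, the limit is \eqref{eq:crit} multiplied by $[K':F]$.

In general, these objects are defined over a finitely generated $\Qbar$-subalgebra of $\C$. Specialize it at a general $\Qbar$-point. The curve stays smooth and irreducible, the map stays non-isotrivial and non-Latt\`es of degree $d$, and the degree of its coefficient vector is unchanged. For each critical point $c$ and each $j$, the degree of $\psi^j(c)$ can only drop. So \eqref{eq:crit} for the specialized map implies \eqref{eq:crit} for $\psi$. This proves the claim.

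It follows that some critical point $c$ of $\psi$ has $\hat h(c)\geq2\epsilon R$, where $\epsilon=\epsilon(d)>0$. Normalize a non-zero coefficient of $\psi$ to be $1$, and let $K_0\subseteq K'$ be generated over $F$ by $c$ and the coefficients. These generators have height at most $R$ and degree at most $\gamma'$. Since $\rho(F)=0$, part (a) follows from Lemma \ref{lem:disc}. Part (b) follows from Theorem \ref{thm:ram}(2).

For (c), let $\widetilde K$ be the Galois closure of $K'/K_0$, and let $E$ be that of $K(\alpha)/K$. Then $\theta(\alpha)$ is defined over $E\widetilde K$, and $\Gal(E\widetilde K/\widetilde K)$ embeds in $G(\alpha/K)$. The Galois closure of $E\widetilde K/K_0$ is a compositum of conjugates of $E\widetilde K$, which are Galois over $\widetilde K$ with isomorphic groups. Take $\Gamma$ and $\Gamma_0$ to be the groups of this closure over $K_0$ and over $\widetilde K$.
\end{proof}

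\section{Galois Groups of Periodic Points}\label{sec:periodic}
In this section $\psi$, $K_0$ and $R$ are as in Proposition \ref{prop:model}. We prove Theorem \ref{thm:alt} in the following form.

\begin{proposition}\label{prop:alt}
There are $\delta=\delta(d)>0$ and $n_0=n_0(d,\gamma)$ such that, if $\alpha$ has exact period $n\geq n_0$ under $\psi$, then $G(\alpha/K_0)$ involves $A_m$ for some $m\geq e^{\delta n}$.
\end{proposition}

By a \emph{good inertia element} of a finite Galois extension, we mean an element of the inertia group of a good point $v$. We use bars for values at $v$. Thus $\overline\psi\in\C(z)$ has degree $d$, and $\overline{\sigma x}=\overline x$ for every $\sigma$ in the inertia group. As in the unicritical case \cite{Bousch,Morton}, the action of inertia on cycles is governed by parabolic points.

\begin{lemma}\label{lem:support}
A good inertia element moves at most $4d-4$ cycles of $\psi$ of exact period $n$.
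\end{lemma}
\begin{proof}
The fixed point divisor of $\psi^n$ specializes at $v$ to that of $\overline\psi^{\,n}$. If $\sigma$ moves a cycle, then the points of this cycle specialize to multiple fixed points of $\overline\psi^{\,n}$. So the cycle specializes to a parabolic cycle of $\overline\psi$, say of period $p$ and with multiplier of order $q$, where $pq\mid n$. Let $\nu\geq1$ be its number of cycles of attracting petals. Each of its points has multiplicity $\nu q+1$ as a fixed point of $\overline\psi^{\,n}$. Hence at most $p(\nu q+1)/n\leq2\nu$ cycles of exact period $n$ specialize to it. By Fatou's theorem, each cycle of attracting petals attracts a critical point; see \cite[\S10]{Milnor}. So the sum of the numbers $\nu$ over all parabolic cycles is at most $2d-2$.
\end{proof}

We combine this with a classical result on permutation groups; see \cite[\S3.3]{DM}.

\begin{theorem}[Jordan]\label{thm:Jordan}
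For every $b$ there is an integer $m_0(b)$ with the following property. If a primitive permutation group of degree $m\geq m_0(b)$ has a non-trivial element moving at most $b$ points, then it contains $A_m$.
\end{theorem}

\begin{proof}[(Proof of Proposition \ref{prop:alt})]
Put $b=4d-4$ and $G=G(\alpha/K_0)$. Let $O$ be the cycle of $\alpha$, and let $\Omega$ be the set of cycles conjugate to $O$. We consider the blocks $B$ of the action of $G$ on $\Omega$ that contain $O$, including $\{O\}$ and $\Omega$. Let $K_B$ be the fixed field of the stabilizer of $B$. Call $B$ \emph{unramified} if every good inertia element stabilizes $B$. Equivalently, $K_B/K_0$ is ramified only above bad points. The block $\Omega$ is unramified. So is every block with more than $b$ elements, because a good inertia element fixes one of its members by Lemma \ref{lem:support}.

Suppose that $B$ is unramified. Then $\rho(K_B)\leq\rho(K_0)+R$ by \eqref{eq:RH}, and $[K_B(\alpha):K_B]\leq n\,\#B$. For $n\geq n_1$, Proposition \ref{prop:model} and Theorem \ref{thm:ram}(1) give
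\[\epsilon nR\leq\rho(K_B(\alpha))\leq(C+1)R+10R\log_2(2n\,\#B).\]
Since $R>0$, we conclude that $\#B\geq2^{\epsilon n/20}$ once $n$ is large in terms of $d$ and $\gamma$.

Now let $B$ be a minimal unramified block, and let $B'$ be a maximal block with $O\in B'\subsetneq B$. Then $B'$ is not unramified, so $\#B'\leq b$. The stabilizer of $B$ acts primitively on the translates of $B'$ inside $B$, and their number is
\[m=\#B/\#B'\geq2^{\epsilon n/20}/b.\]
Some good inertia element moves $B'$. It stabilizes $B$, and it moves at most $b$ translates of $B'$ by Lemma \ref{lem:support}. For large $n$, Theorem \ref{thm:Jordan} shows that this primitive group contains $A_m$. We may take $\delta=\epsilon/40$.
\end{proof}

\begin{proof}[(Proof of Theorem \ref{thm:alt})]
Choose $t\in K$ with $[K:\C(t)]\leq\gamma$, and apply Proposition \ref{prop:alt} to $\theta(\alpha)$. The group $\Gamma$ of Proposition \ref{prop:model}(c) then involves $A_m$ with $m\geq e^{\delta n}$. After increasing $n_0$, we have $m>\max\{4,\gamma'\}$, so $A_m$ is simple and is not involved in $S_{\gamma'}$. A simple group involved in an extension of finite groups is involved in the kernel or in the quotient. Hence $A_m$ is involved in a power of $G(\alpha/K)$, and so in $G(\alpha/K)$ itself. In particular, solvable periodic points have period less than $n_0$, and this bounds their number.
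\end{proof}

\section{Group Laws}\label{sec:laws}
It remains to treat points that take a long time to reach their cycle. Their Galois groups may be solvable, so we argue differently. We show that these groups contain elements of small support at many levels of the preimage tree, and that this is incompatible with a short law.

\begin{definition}
Let a group $G$ act transitively on each of the finite sets $\Omega_0,\dots,\Omega_N$, and let $\Omega_{j+1}\to\Omega_j$ be equivariant maps whose fibers have at most $d$ elements. A level $j<N$ is \emph{$b$-active} if some $\sigma\in G$ acts trivially on $\Omega_j$ and non-trivially on $\Omega_{j+1}$, and the points of $\Omega_N$ moved by $\sigma$ lie above at most $b$ points of $\Omega_j$.
\end{definition}

The following lemma adapts Ab\'ert's argument for separating actions \cite{Abert}.

\begin{lemma}\label{lem:nolaw}
There is an integer $s_0=s_0(d,b,\ell)$ such that, if at least $s_0$ levels are $b$-active, then $G$ satisfies no law of length $\ell$.
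\end{lemma}
\begin{proof}
Write $p^{(j)}$ for the image in $\Omega_j$ of a point $p\in\Omega_N$. For each active level $j$, fix an element $\sigma_j$ as in the definition. For a conjugate $\tau$ of $\sigma_j$, let $A(\tau)\subseteq\Omega_j$ be the image of the set of points of $\Omega_N$ moved by $\tau$, so that $\#A(\tau)\leq b$. For $\xi\in\Omega_{j+1}$, let $\mathcal C(\xi)$ be the set of conjugates of $\sigma_j$ that move $\xi$. It is non-empty by transitivity. Say that $\eta\in\Omega_j$ \emph{obstructs} $\xi$ if $\eta\in A(\tau)$ for at least $\#\mathcal C(\xi)/\ell$ elements $\tau\in\mathcal C(\xi)$. Each $\xi$ is obstructed by at most $b\ell$ points. Since the relation is $G$-invariant and $\#\Omega_{j+1}\leq d\,\#\Omega_j$, each $\eta$ obstructs at most $db\ell$ points.

Put $s_\ell=0$. For $k=\ell-1,\dots,0$, put $s_k=s_{k+1}+t_k$, where $t_k$ is the least integer with
\[2^{t_k}>\ell\,(1+db\ell\,s_{k+1}).\]
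Let $J_k$ be the set of the $s_k$ largest active levels. Let $w=y_\ell\cdots y_1$ be a reduced word, each $y_i$ being a variable or the inverse of one, and fix $p_0\in\Omega_N$. A substitution of elements of $G$ for the variables determines points $p_i=y_i\,p_{i-1}$. We show by induction on $k\leq\ell$ that there is a substitution for which:
\begin{enumerate}
\item[(i)] the points $p_0,\dots,p_k$ are distinct;
\item[(ii)] $p_i^{(j)}$ does not obstruct $p_k^{(j+1)}$ whenever $i<k$ and $j\in J_k$.
\end{enumerate}
The case $k=\ell$ gives $wp_0\neq p_0$, which proves the lemma. The case $k=0$ is trivial.

Assume (i) and (ii) for some $k<\ell$, and let $H$ be the pointwise stabilizer of $p_0,\dots,p_{k-1}$. Let $j\in J_k\setminus J_{k+1}$. By (ii), there is a $\tau\in\mathcal C(p_k^{(j+1)})$ such that $A(\tau)$ contains no $p_i^{(j)}$ with $i<k$. This element lies in $H$, fixes $p_k^{(j)}$, and moves $p_k^{(j+1)}$. So the $H$-orbit of $p_k^{(j+1)}$ is at least twice as large as that of $p_k^{(j)}$. Let $j^*$ be the largest element of $J_k\setminus J_{k+1}$. We can then choose $2^{t_k}$ elements $\tau\in H$ for which the points $\tau p_k$ have distinct images at level $j^*+1$, and hence at every larger level.

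Let $g\in G$ be the current value of $y_{k+1}$. For one of the chosen $\tau$, change the corresponding variable so that this value becomes $g\tau$. This does not change $p_0,\dots,p_k$. Indeed, let $1\leq i\leq k$. If $y_i=y_{k+1}$, then $g\tau p_{i-1}=gp_{i-1}=p_i$. If $y_i=y_{k+1}^{-1}$, then $i<k$ because $w$ is reduced, and $\tau^{-1}g^{-1}p_{i-1}=\tau^{-1}p_i=p_i$. The next point becomes $p_{k+1}=g\tau p_k$. Among the $2^{t_k}$ choices of $\tau$, at most $\ell$ violate (i) for $k+1$, and at most $\ell\cdot s_{k+1}\cdot db\ell$ violate (ii). So some choice satisfies both.
\end{proof}

We now produce active levels from the lower bound on ramification. Let $\psi$, $K_0$ and $R$ be as in Proposition \ref{prop:model}. Let $\alpha$ be a point that reaches a cycle $O$ of $\psi$ after exactly $N$ steps, and put $\alpha_j=\psi^{N-j}(\alpha)$ for $0\leq j\leq N$. Let $K_1=K_0(\alpha_0)$ and $G=G(\alpha/K_1)$. The orbits $\Omega_j=G\alpha_j$, with the maps induced by $\psi$, form a tower as in the definition above.

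\begin{lemma}\label{lem:active}
Let $b=(2d-2)2^{2d-2}$. For every $i\geq1$ there is an integer $J>i$, depending only on $i$, $d$, $\gamma$ and $\#O$, such that if $N\geq J$, then some level $j$ with $i\leq j<J$ is $b$-active.
\end{lemma}
\begin{proof}
Implied constants depend only on $i$, $d$, $\gamma$ and $\#O$. The set $P=O\cup\Omega_1\cup\dots\cup\Omega_i$ is $G$-stable and has $O(1)$ elements, each of height at most $R$. Let $S\subset X_{K_1}$ consist of the bad points and of the points above which two elements of $P$ take the same value. Applying \eqref{eq:product} over $K_1(P)$ gives $\#S/[K_1:F]=O(R)$. Also $\rho(K_1)=O(R)$, by Proposition \ref{prop:model}(a) and Theorem \ref{thm:ram}(1). If $K_1(\alpha_J)/K_1$ were unramified outside $S$, then \eqref{eq:RH} would give $\rho(K_1(\alpha_J))=O(R)$. The orbit of $\alpha_J$ has more than $J$ points, so this contradicts Proposition \ref{prop:model}(b) once $J$ is large enough. Fix such a $J>i$.

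There is then a point $v$ not above $S$, and an element $\sigma\in G$ of its inertia group, such that $\sigma$ acts non-trivially on $\Omega_J$. The elements of $P$ have distinct values at $v$, so $\sigma$ fixes all of them. Let $j$ be the largest level on which $\sigma$ acts trivially. Then $i\leq j<J$, and it remains to bound the support of $\sigma$.

The values at $v$ of the points of $\Omega_1$ do not lie in the cycle $\overline O$. Hence, for $\beta\in\Omega_j$, the point $\overline\beta$ reaches $\overline O$ after exactly $j$ steps. This has two consequences. First, a forward orbit of $\overline\psi$ contains at most one such point $\overline\beta$. Second, the points $\overline\beta,\overline\psi(\overline\beta),\dots,\overline\psi^{\,j-1}(\overline\beta)$ are distinct. The local degree of $\overline\psi^{\,j}$ at $\overline\beta$ is therefore at most the product of the local degrees of $\overline\psi$ at all its critical points, which is at most $2^{2d-2}$. Since $\Omega_j\subseteq\psi^{-j}(\alpha_0)$, at most $2^{2d-2}$ points of $\Omega_j$ share a value at $v$. Altogether, at most $b$ points of $\Omega_j$ have their value in the forward orbit of a critical point of $\overline\psi$.

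Now suppose that $\sigma$ moves $p\in\Omega_N$, and let $l>j$ be the least level with $\sigma p^{(l)}\neq p^{(l)}$. Then $p^{(l)}$ and $\sigma p^{(l)}$ are distinct preimages of $p^{(l-1)}$ with the same value at $v$. This value must be a critical point of $\overline\psi$. So $p^{(j)}$ is one of the at most $b$ points just described.
\end{proof}

For Latt\`es maps we use modular curves instead, through the following result \cite{Abramovich}.

\begin{theorem}[Abramovich]\label{thm:Abramovich}
The modular curve attached to a congruence subgroup of index $D$ in $\mathrm{PSL}_2(\Z)$ has gonality at least $7D/800$ over $\C$.
\end{theorem}

\begin{proof}[(Proof of Theorem \ref{thm:law})]
Let $w$ be a law of length $\ell$ satisfied by $\Gal(L/K)$, and choose $t\in K$ with $[K:F]\leq\gamma$. Below, ``bounded'' means bounded in terms of $d$, $\gamma$ and $\ell$.

\medskip\noindent\textbf{Case (1):} Suppose that $\phi$ is not a Latt\`es map. Take $\theta$, $\psi$ and $K_0$ from Proposition \ref{prop:model}. Let $\alpha$ be the image under $\theta$ of a point of $\PrePer(\phi,L)$, and use the notation introduced before Lemma \ref{lem:active}. Replacing each variable $x$ in $w$ by $x^{\gamma'!}$ gives a law $w'$ of length $\ell'=\gamma'!\,\ell$. By Proposition \ref{prop:model}(c), the group $G(\alpha/K_0)$ satisfies $w'$. So does every group that it involves.

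The group $A_m$ does not satisfy $w'$ when $m\geq\ell'+3$. Indeed, since $w'$ is reduced, we can substitute permutations of $\{0,\dots,\ell'\}$ so that its $i$th letter from the right sends $i-1$ to $i$, and two further points suffice to make these permutations even. Proposition \ref{prop:alt}, applied to $\alpha_0$, now shows that the period $\#O$ is bounded.

The group $G=G(\alpha/K_1)$ also satisfies $w'$. By Lemma \ref{lem:nolaw}, fewer than $s_0(d,b,\ell')$ levels are $b$-active. Applying Lemma \ref{lem:active} repeatedly, each time with $i$ equal to the previous $J$, we deduce that $N$ is bounded. Thus every point of $\PrePer(\phi,L)$ solves an equation $\phi^{i}(z)=\phi^j(z)$ with $i>j$ bounded. There are boundedly many such points.

\medskip\noindent\textbf{Case (2):} Suppose that $\phi$ is a Latt\`es map. We use the description of these maps in \cite{MilnorLattes}. Since $\phi$ is non-isotrivial, the underlying elliptic curve $E$ has non-constant $j$-invariant. Hence $\phi$ is induced on $E/\{\pm1\}$ by a map $P\mapsto aP+Q$ with $a\in\Z$, $|a|\geq2$ and $2Q=0$, and its postcritical set is the image of $E[2]$. These four points are defined over an extension $K'/K$ of degree at most $24$. After conjugating over $K'$, we may assume that $E$ is a Legendre curve over $K'$ and that the quotient map is the $x$-coordinate. The preperiodic points are then the points $x(P)$ with $P$ torsion, and it suffices to bound the order of $P$ when $x(P)\in\PP^1(LK')$.

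Let $\Gamma$ be the image of $\Gal(\overline{F}/K')$ acting on the torsion of $E$. It lies in $\SL_2(\widehat\Z)$ by the Weil pairing. For each $n$, the curve $X_{K'}$ dominates the modular curve attached to $\pm\Gamma$ modulo $n$, so this modular curve has gonality at most $24\gamma$. By Theorem \ref{thm:Abramovich}, the index of $\Gamma$ is at most some integer $D=D(\gamma)\geq2$. Thus $\Gamma$ contains the free group $\mathcal F\subset\SL_2(\Z)$ of rank two generated by
\[\begin{pmatrix}1&D!\\0&1\end{pmatrix}\qquad\text{and}\qquad\begin{pmatrix}1&0\\D!&1\end{pmatrix}.\]
The values of $w$ on $\mathcal F$ generate a non-trivial normal subgroup of $\mathcal F$. Such a subgroup is non-abelian, so it contains a matrix $U$ with $\operatorname{tr}U\neq\pm2$. We may choose $U$ depending only on $D$ and $w$. It is the image of a product of values of $w$ and their inverses in $\Gal(\overline{F}/K')$, and any such product fixes $LK'$. Therefore $x(P)\in\PP^1(LK')$ implies $UP=\pm P$. So $P$ is killed by the non-zero integer
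\[\det(U-1)\det(U+1)=4-(\operatorname{tr}U)^2.\]
Up to renaming variables there are only finitely many laws of length $\ell$, so this integer is bounded.
\end{proof}

\end{document}
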